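\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Energy transfer and growth of Sobolev norms\\ for the Klein--Gordon--Schr\"odinger system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Klein--Gordon--Schr\"odinger system with Yukawa coupling on the line and on the plane. Its solutions are global and bounded in $H^1$. We prove that the solution with Baire generic smooth data is unbounded in $H^s$ for every $s>1$, and that for large $s$ its norm grows like a power of time along a sequence of times. Such data exist in every neighborhood of zero. We also prove that a solution of any prescribed positive energy, up to a small error, can move almost all of this energy from wavevectors of order one to arbitrarily large wavevectors. The transfer goes through a ladder of three-wave resonances, each of which converts one wavepacket into the next almost completely.
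\end{abstract}

\section{Introduction}

This paper concerns the long-time behavior of the Klein--Gordon--Schr\"odinger (KGS) system
\begin{equation}
i\partial_tu+\Delta u=-\phi u,\qquad \partial_t^2\phi-\Delta\phi+\phi=|u|^2,\qquad x\in\R^d,  \label{kgs}
\end{equation}
where (i) $u(t,x)$ is a complex nucleon field; (ii) $\phi(t,x)$ is a real meson field; (iii) the dimension is $d=1$ or $d=2$. Conservation of mass and energy keeps $u(t)$ bounded in $H^1$. It gives no bound in $H^s$ for $s>1$, and growth of these norms measures the transfer of energy to short waves. Whether such growth occurs in Hamiltonian wave equations, and at what rate, is a problem raised by Bourgain \cite{B}.

For the KGS system in dimensions two and three, Gr\"unrock and Pecher \cite{GP} proved the upper bound $\|u(t)\|_{H^s}\le C(1+t)^{s-1}$ for even $s\ge4$. Results on small solutions describe asymptotically free behavior. They include wave operators for localized final states on the plane \cite{OT}, \cite{Sh}, and scattering in three dimensions for small localized data \cite{You} and small radial data \cite{BC}. To our knowledge, no solution with an unbounded Sobolev norm was known for $d\le3$. The unbounded solutions of \cite{HKT} occur for $d=4$, where the conservation laws no longer control the energy norm.

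We prove for $d=1,2$ that: (i) almost all the energy of a solution can pass from bounded to arbitrarily large wavevectors; (ii) \emph{a generic smooth solution is unbounded in $H^s$ for every $s>1$}; (iii) for large $s$ it exceeds $t^{\gamma(s-1)}$ along a sequence of times, with an absolute constant $\gamma>0$. The range of $s$ in (ii) is sharp. By (iii), the bound of \cite{GP} on the plane cannot be replaced by a subpolynomial one, even for small smooth data.

Growth of Sobolev norms has been studied mostly when some of the space variables are periodic. For the cubic Schr\"odinger equation, arbitrarily large finite growth on $\mathbb T^2$ was obtained in \cite{CKSTT}, and unbounded orbits on $\R\times\mathbb T^2$ in \cite{HPTV}. Chen recently constructed unbounded orbits on $\mathbb T^2$ \cite{C1} and announced smooth ones with the sharp rate \cite{C2}. Baire's theorem was used to pass from finite growth to generic unbounded orbits by Hani \cite{H} and by G\'erard and Grellier \cite{GG}. On the line, unbounded orbits are known for the dispersionless Szeg\H{o} equation \cite{P}. In (\ref{kgs}), by contrast, both fields disperse in all directions.

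The physical reason for the growth is the following. A meson with a small wavenumber $\kappa$ has frequency close to $1$. A nucleon with a large wavenumber $k$ absorbs it resonantly if $2k\kappa\approx1$, and then $k^2$ increases by about $1$. Thus a nucleon can be accelerated without limit by mesons of long wavelength, which cost no more in $H^s$ than in $L^2$. Wavepackets of amplitude $\varepsilon$ and length $\varepsilon^{-1}$ interact with strength of order one while they cross. If their width is $W\gg\varepsilon^{-1/2}$, they do not diffract during this time. Their energy is of order $\varepsilon W^{d-1}$, which can be made small when $d\le2$.

This argument does not say how much meson energy is wasted, and for $s$ close to $1$ very little waste is allowed. The proof therefore uses the following ingredients.

\begin{itemize}
\item The wavenumbers form a ladder which is closed under resonant interactions. The envelopes then obey a finite system of transport equations.
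\item We solve this system backwards in time, as a sequence of decays. A weak meson pulse makes a long nucleon pulse decay almost completely, and the resulting nucleon pulse is again long in the required sense.
\item Many copies of a small solution, placed far apart, evolve almost independently for a given time. This turns a large relative growth into a large absolute growth.
\end{itemize}

The paper is organized as follows. Section 2 states the results. Section 3 defines wavepackets and the ladder. Section 4 introduces the interaction system and proves that it approximates (\ref{kgs}). Section 5 constructs its solutions with almost complete transfer. Section 6 proves the superposition principle and deduces (i) and (ii). Section 7 proves (iii).

\section{Statement of results}

We first recall the basic properties of the flow and then formulate the new results.

\subsection{Solutions and their basic properties}

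Let $D=-i\nabla$ and $\la\xi\ra=(1+|\xi|^2)^{1/2}$. The Fourier transform is unitary, and $\|\cdot\|$ is the $L^2$ norm. In terms of $N=\phi+i\la D\ra^{-1}\partial_t\phi$ the system (\ref{kgs}) becomes
\begin{equation}
(\partial_t+i|D|^2)u=i(\re N)u,\qquad (\partial_t+i\la D\ra)N=i\la D\ra^{-1}|u|^2.  \label{sys}
\end{equation}
We write $U=(u,N)$, so that $U\in H^\sigma$ means $(u,\phi,\partial_t\phi)\in H^\sigma\times H^\sigma\times H^{\sigma-1}$. The space $H^\infty=\bigcap_\sigma H^\sigma$ has its Fr\'echet topology. The conserved quantities are $\|u\|$ and
\[
\mathcal E(U)=\|\nabla u\|^2+\tfrac12\|\la D\ra N\|^2-\int(\re N)|u|^2\,dx .
\]

For every $\sigma>1$ the system defines a global continuous flow $\mathcal S(t)$ on $H^\sigma$. We recall the standard reasons. Local well-posedness holds because $H^\sigma$ is an algebra. The cubic term in $\mathcal E$ is at most $C\|N\|_{H^1}\|u\|^{5/3}\|u\|_{H^1}^{1/3}$, so $\sup_t\|U(t)\|_{H^1}$ is bounded in terms of $\|U(0)\|_{H^1}$. The $H^\sigma$ norm grows at a relative rate at most $C\|U\|_{L^\infty}$, and the Brezis--Gallou\"et inequality bounds this by $C\log^{1/2}(2+\|U\|_{H^\sigma})$.

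Below, $u(t)$ is the first component of $\mathcal S(t)U_0$, and $d\in\{1,2\}$.

\subsection{Formulation of new results}

\begin{theorem}[energy transfer]\label{Ttransfer}
Let $\sigma\ge2$, $E>0$, $K>0$ and $0<\eta<1$. There exist $U_0\in C_c^\infty(\R^d)$ and $t_*>0$ such that
\begin{gather}
|\mathcal E(U_0)-E|<\eta E,\qquad \|U_0\|^2<3E,\qquad \int_{|\xi|\ge2}\la\xi\ra^{2\sigma}|\hat U_0|^2\,d\xi<\eta E,  \label{init}\\
\int_{|\xi|\ge K}|\xi|^2|\hat u(t_*,\xi)|^2\,d\xi>(1-\eta)E.  \label{final}
\end{gather}
\end{theorem}

In particular, $\|U_0\|_{H^\sigma}^2\le(3\cdot5^\sigma+1)E$, while $\|u(t_*)\|_{H^s}^2\ge(1-\eta)EK^{2s-2}$ for $s>1$. The main result of the paper concerns individual orbits.

\begin{theorem}[generic unbounded orbits]\label{Tgeneric}
Let $1<\sigma\le\infty$. For all $U_0$ in a dense $G_\delta$ subset of $H^\sigma$,
\[
\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty\quad\text{for every real $s$ with } 1<s\le\sigma .
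\]
\end{theorem}

\begin{theorem}[polynomial growth]\label{Tpoly}
There are absolute constants $s_0>1$ and $\gamma>0$ such that, for all $U_0$ in a dense $G_\delta$ subset of $H^\infty$,
\[
\limsup_{t\to+\infty}t^{-\gamma(s-1)}\|u(t)\|_{H^s}=\infty\quad\text{for every } s\ge s_0 .
\]
\end{theorem}

\begin{remark}
A solution which scatters in $H^s$ is bounded in $H^s$. Hence no smallness condition in unweighted Sobolev spaces implies scattering in $H^s$, $s>1$. Our perturbations are not small in weighted spaces, so there is no conflict with \cite{OT}, \cite{Sh}. We do not claim that the norms tend to infinity, and we do not optimize $s_0$ and $\gamma$.
\end{remark}

\section{Conditions and definitions}

\subsection{Wavepackets}

For $0<\varepsilon<1$ we use the slow variables $T=\varepsilon t$, $X=\varepsilon x_1$ and, if $d=2$, $Y=\varepsilon^{3/4}x_2$. For $d=1$ the variable $Y$ and its dual variable are omitted.

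\begin{definition}[wavepacket]
Let $A(T,X,Y)$ be smooth and compactly supported in $(X,Y)$. The wavepacket with envelope $A$, wavenumber $k$ and frequency $\Omega$ is
\[
[A]_{k,\Omega}(t,x)=A(\varepsilon t,\varepsilon x_1,\varepsilon^{3/4}x_2)\,e^{i(kx_1-\Omega t)} .
\]
\end{definition}

We have $\|\varepsilon[A]\|=\mu\|A\|$, where
\[
\mu=\varepsilon^{1/2}\ \text{ if } d=1,\qquad \mu=\varepsilon^{1/8}\ \text{ if } d=2 .
\]
The Fourier transform of $[A]_{k,\Omega}$ at $\xi=ke_1+(\varepsilon\zeta_1,\varepsilon^{3/4}\zeta_2)$ is a multiple of $\hat A(\zeta)$, and its $L^1$ norm is $\|\hat A\|_{L^1}$. Let $f=\varepsilon\sum_j[A_j]_{k_j,\Omega_j}$ be a finite sum with distinct $k_j$, and let $q$ be a continuous weight of polynomial growth. For fixed $T$, dominated convergence gives
\begin{equation}
\lim_{\varepsilon\to0}\mu^{-2}\int q\,|\hat f|^2\,d\xi=\sum_jq(k_je_1)\|A_j(T)\|^2.  \label{weights}
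\end{equation}

Let $\Lambda(\xi)$ be $|\xi|^2$ or $\la\xi\ra$. Its Hessian has norm at most $2$, and $\nabla\Lambda(ke_1)$ is parallel to $e_1$. By Taylor's formula,
\begin{equation}
\begin{gathered}
(\partial_t+i\Lambda(D))[A]=i(\Lambda(ke_1)-\Omega)[A]+\varepsilon\big[(\partial_T+\partial_1\Lambda(ke_1)\partial_X)A\big]+[r],\\
|\hat r(\zeta)|\le\varepsilon^{3/2}|\zeta|^2|\hat A(\zeta)|,
\end{gathered}  \label{taylor}
\end{equation}
where all brackets carry the indices $k,\Omega$.

\subsection{The resonant ladder}

For every $k\ge1$ the equation
\begin{equation}
(k+\kappa)^2-k^2=\la\kappa\ra  \label{res}
\end{equation}
has exactly one positive root $\kappa$. Indeed, it reads $2k+\kappa=(1+\kappa^{-2})^{1/2}$, where the left side increases and the right side decreases from $\infty$ to $1$.

\begin{definition}[ladder]
Let $k_0=1$ and $k_{j+1}=k_j+\kappa_j$, where $\kappa_j$ is the positive root of (\ref{res}) for $k=k_j$. We put
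\[
\omega_j=\la\kappa_j\ra,\qquad v_j=2k_j,\qquad w_j=\kappa_j/\omega_j,\qquad g_j=(2\omega_j)^{-1/2}.
\]
\end{definition}

The numbers $v_j$ and $w_j$ are the group velocities. It follows from (\ref{res}) that
\begin{equation}
\frac1{3k_j}\le\kappa_j<1,\qquad 1+j\le k_j^2\le1+2j,\qquad 0<w_j<1,\qquad 2\le v_j<v_{j+1}.  \label{bounds}
\end{equation}
The next lemma says that the ladder is resonance invariant, in the terminology of Babin and Figotin \cite{BF}: resonant products of its modes create no other modes.

\begin{lemma}[resonances]\label{Lres}
For all $j,l\ge0$,
\begin{align*}
(k_l+\kappa_j)^2-(k_l^2+\omega_j)&=2\kappa_j(k_l-k_j),\\
(k_l-\kappa_j)^2-(k_l^2-\omega_j)&=2\kappa_j(k_{j+1}-k_l).
\end{align*}
Moreover, $\la k_l-k_j\ra=k_l^2-k_j^2$ if and only if $l=j+1$.
\end{lemma}

\begin{proof}
The identities follow from $\omega_j=2k_j\kappa_j+\kappa_j^2$. The last equation forces $k_l>k_j$, and it then says that $k_l-k_j$ is the positive root of (\ref{res}) for $k=k_j$.
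\end{proof}

\section{Wavepacket interaction system}

Fix an integer $J\ge1$. We look for solutions of (\ref{sys}) close to $U^{(1)}=(u^{(1)},N^{(1)})$, where
\begin{equation}
u^{(1)}=\varepsilon\sum_{j=0}^J[A_j]_{k_j,k_j^2},\qquad N^{(1)}=\varepsilon\sum_{j=0}^{J-1}2g_j[\Psi_j]_{\kappa_j,\omega_j}.  \label{ansatz}
\end{equation}
Keeping the resonant products listed in Lemma \ref{Lres}, we obtain the \emph{interaction system}
\begin{align}
(\partial_T+v_j\partial_X)A_j&=ig_{j-1}\Psi_{j-1}A_{j-1}+ig_j\bar\Psi_jA_{j+1},&&0\le j\le J,  \label{IA}\\
(\partial_T+w_j\partial_X)\Psi_j&=ig_j\bar A_jA_{j+1},&&0\le j<J.  \label{IP}
\end{align}
Terms with an index out of range are omitted. The variable $Y$ is only a parameter.

\begin{lemma}[solvability]\label{Lsolv}
The system (\ref{IA})--(\ref{IP}) is globally well-posed in $L^2(\R_X)$, with uniqueness among solutions whose right-hand sides belong to $L^1_{\rm loc}(\R_T;L^2)$. Its speed of propagation is at most $v_J$. It conserves $\sum_j\|A_j\|^2$ and
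\begin{equation}
e=\sum_jk_j^2\|A_j\|^2+\sum_j\omega_j\|\Psi_j\|^2 .  \label{e}
\end{equation}
Smooth data with compact support in $(X,Y)$ give smooth solutions with compact support in $(X,Y)$.
\end{lemma}

\begin{proof}
Free waves with velocities $c\ne c'$ satisfy
\[
\|f(X-cT)f'(X-c'T)\|_{L^2_{T,X}}=|c-c'|^{-1/2}\|f\|\,\|f'\| .
\]
On a time interval of length $\delta$, give a component with velocity $c$ the norm $\|f(0)\|+\|(\partial_T+c\partial_X)f\|_{L^1L^2}$. In each product in the system the two factors have different velocities. By Duhamel's formula, its $L^1L^2$ norm is at most $C\delta^{1/2}$ times the product of their norms. The contraction principle gives local well-posedness, with $\delta$ depending only on the $L^2$ norm of the data. The same estimate on trapezoids gives finite speed of propagation.

Direct differentiation shows that $\sum_l\|A_l\|^2$ and $\|\Psi_j\|^2+\sum_{l>j}\|A_l\|^2$, $0\le j<J$, are conserved. Hence solutions are global. Since $k_{j+1}^2-k_j^2=\omega_j$, the quantity $e$ is a linear combination of these integrals. Finally, derivatives in $X$ and $Y$ solve linear systems of the same structure, with sources formed from lower derivatives. Smoothness follows by induction.
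\end{proof}

The following statement is of a type standard in resonant geometric optics \cite{JMR}. We give a proof because of the anisotropic scaling. As in \cite{BF}, products are estimated by the $L^1$ norm of the Fourier transform.

\begin{theorem}[wavepacket approximation]\label{Tapprox}
Let $(A,\Psi)$ be a smooth solution of (\ref{IA})--(\ref{IP}) on $[0,T_*]$, compactly supported in $(X,Y)$, and let $\sigma\ge2$. For small $\varepsilon$,
\[
\sup_{0\le t\le T_*/\varepsilon}\|\mathcal S(t)U^{(1)}(0)-U^{(1)}(t)\|_{H^\sigma}\le C\varepsilon^{1/2}\mu,
\]
where $C$ does not depend on $\varepsilon$.
\end{theorem}

\begin{proof}
Put $|f|_\varepsilon=\varepsilon^{-1}\|\hat f\|_{L^1}+\mu^{-1}\|f\|_{H^\sigma}$. The linear propagators preserve this norm, and $|\varepsilon[G]|_\varepsilon\le C$ for a fixed envelope $G$. Young's inequality gives
\begin{equation}
|ff'|_\varepsilon\le C\varepsilon|f|_\varepsilon|f'|_\varepsilon .  \label{alg}
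\end{equation}

Substitute $U^{(1)}$ into the right-hand sides of (\ref{sys}). On each wavepacket replace $\la D\ra^{-1}$ by its value at the wavenumber of that packet. This makes an error $O(\varepsilon^{7/4})$ in $|\cdot|_\varepsilon$ and leaves a finite sum of terms $\varepsilon^2[G]_{k,\Omega}$. Let $\Lambda$ be the symbol of the equation in which such a term occurs.

By Lemma \ref{Lres}, the terms with $\Lambda(ke_1)=\Omega$ are exactly those retained in (\ref{IA})--(\ref{IP}). They cancel the transport terms in (\ref{taylor}). For each remaining term we add the corrector
\begin{equation}
\frac{\varepsilon^2[G]_{k,\Omega}}{i(\Lambda(ke_1)-\Omega)}  \label{corr}
\end{equation}
to the corresponding component. The sum $U^{(2)}$ of the correctors has $|U^{(2)}|_\varepsilon\le C\varepsilon$. By (\ref{taylor}) and (\ref{alg}), $U^{(1)}+U^{(2)}$ solves (\ref{sys}) with a residual $O(\varepsilon^{3/2})$ in $|\cdot|_\varepsilon$. Its difference $R$ from the exact solution therefore satisfies
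\[
|R(t)|_\varepsilon\le C\varepsilon^{1/2}+C\varepsilon\int_0^t\big(|R|_\varepsilon+|R|_\varepsilon^2\big)\,dt',\qquad t\le T_*/\varepsilon .
\]
Gronwall's inequality and a continuity argument give $|R|_\varepsilon\le C\varepsilon^{1/2}$.
\end{proof}

\section{Energy transfer in the interaction system}

In this section we construct a solution which descends the ladder, and then reverse time. The variable $Y$ appears only in the final corollary. We put
\[
H(f)=\|f'\|^2+\|f\|_{L^4}^4,\qquad h(f)=H(f)/\|f\|^6,
\]
where the prime now denotes the derivative. A pulse is regarded as long if $h(f)$ is small. We also fix $\theta\in C_c^\infty((0,1))$ with $\theta\ge0$ and $\int\theta=1$.

\subsection{A single resonant triad}

After a change of variables, one step of the ladder is described by
\begin{equation}
\partial_ya=i\bar pb,\qquad(\partial_y-\partial_\tau)b=ipa,\qquad\partial_\tau p=i\bar ab .  \label{three}
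\end{equation}
This three-wave system is integrable \cite{ZM}. The relation between its incoming and outgoing scattering data, and the resulting depletion of the wave $b$, are described in \cite{KRB}. We prove the quantitative version that we need, including the separation of the waves.

We use one fact from scattering theory. For a compactly supported $f\in H^1(\R)$ and $\lambda\in\R$, solve
\[
z_1'=i\lambda z_1+fz_2,\qquad z_2'=\bar fz_1,
\]
with $z=(0,1)$ to the right of the support of $f$. To the left of the support, $|z_1|$ is a constant $R_f(\lambda)$. Put $G_f=\log(1+R_f^2)$. The trace identities of the defocusing Zakharov--Shabat problem \cite[Part I, Chapter I]{FT} state that, for $f\in C_c^\infty$,
\[
\frac1{2\pi}\int G_f\,d\lambda=\|f\|^2,\qquad\frac1{2\pi}\int\lambda^2G_f\,d\lambda=H(f).
\]
Consequently, for every $B>0$,
\begin{equation}
\|f\|^2-B^{-2}H(f)\le\frac1{2\pi}\int_{-B}^BG_f\,d\lambda\le\|f\|^2 .  \label{trace}
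\end{equation}
By mollification, (\ref{trace}) holds for all compactly supported $f\in H^1$.

\begin{lemma}[depletion]\label{Ldep}
Let $0\ne f\in H^1(\R)$ be supported in $[0,\tau_1]$, and put $m=\|f\|^2$ and $H=H(f)$. There exist $p_0\in C_c^\infty((0,\infty))$, with $\|p_0\|^2\le CH^{1/3}$ for an absolute constant $C$, and a continuous solution of (\ref{three}) on $\R^2$ with the following properties.
\begin{enumerate}
\item[(i)] $(a,b,p)=(0,f(\tau+y),0)$ for $y\le0$, and $(a,b,p)=(0,0,p_0(y))$ for $y\ge0$, $\tau\le-y$.
\item[(ii)] $\sup_\tau\int_0^\infty(|b|^2+|p|^2)\,dy<\infty$.
\item[(iii)] The function $a$ is bounded and vanishes for $\tau$ outside a fixed bounded interval. As $y\to\infty$ it converges pointwise to $a_+\in H^1$, and
\[
H(a_+)\le H,\qquad m-2H^{1/3}\le\|a_+\|^2\le m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B=H^{1/3}$, $\rho=1/(2B)$ and $p_0(y)=\frac\pi{2\rho}\theta(y/\rho)$. Then $\|p_0\|^2=CB$.

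\emph{Existence.} For $y\le0$ define the solution by (i). For $y\ge0$ substitute
\[
p(y,\tau)=p_0(y)+i\int_{-\infty}^\tau\bar ab\,d\tau'
\]
into the first two equations, and regard them as an evolution in $y$ with data $(0,f)$. We have $\|p\|_{L^\infty_\tau}\le|p_0|+\|a\|\|b\|$ and $\partial_\tau p=i\bar ab$. Thus the nonlinearity is locally Lipschitz in $H^1$, and $H^2$ regularity persists.

With $Q=|a|^2+|b|^2$, the equations imply
\begin{equation}
\partial_yQ=\partial_\tau|b|^2,\qquad\partial_y|a|^2=\partial_\tau|p|^2 .  \label{MR}
\end{equation}
For $H^2$ solutions they also give
\[
\frac d{dy}\int(|a_\tau|^2+|b_\tau|^2)\,d\tau=-2\int|a|^2\partial_\tau|b|^2\,d\tau=-\frac d{dy}\int Q^2\,d\tau .
\]
By approximation, $H^1$ solutions satisfy
\begin{equation}
\int Q\,d\tau=m,\qquad\int(|a_\tau|^2+|b_\tau|^2+Q^2)\,d\tau=H.  \label{cons}
\end{equation}
Hence the solution exists for all $y\ge0$. For given $p$, the equations for $a,b$ are linear, with speeds $0$ and $-1$. So $a,b$ are supported in $-y\le\tau\le\tau_1$, which proves (i).

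\emph{Separation of the waves.} For $y\ge\rho$ we have $p_0=0$, and (\ref{MR}) gives
\[
\frac d{dy}\int_{-\infty}^{-\rho}|a|^2\,d\tau=|p(y,-\rho)|^2\le m\int_{-\infty}^{-\rho}|a|^2\,d\tau .
\]
The integral vanishes for $y\le\rho$, and therefore for all $y$. Thus $a$ is supported in $-\rho\le\tau\le\tau_1$. Integrating (\ref{MR}) over $[0,y]\times(-\infty,\tau]$ and letting $y\to\infty$, we find for every $\tau$
\[
\int_0^\infty|b|^2\,dy\le m,\qquad\int_0^\infty|p|^2\,dy\le m+\|p_0\|^2 .
\]
This is (ii). It shows that $\int_0^\infty|\partial_ya|\,dy$ is bounded uniformly in $\tau$. So $a$ is bounded and converges, pointwise and in $L^2$, to a function $a_+$. By (\ref{cons}) and lower semicontinuity, $\|a_+\|^2\le m$ and $H(a_+)\le H$.

\emph{The lower bound.} For real $\lambda$ let
\[
\mathcal U=\begin{pmatrix}i\lambda&0&a\\0&i\lambda&b\\\bar a&\bar b&0\end{pmatrix},\qquad
\mathcal W=\begin{pmatrix}0&i\bar p&0\\ip&i\lambda&b\\0&\bar b&0\end{pmatrix}.
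\]
Then
\[
[\mathcal U,\mathcal W]=\begin{pmatrix}0&a\bar b&-i\bar pb\\-\bar ab&0&-ipa\\ip\bar b&i\bar p\bar a&0\end{pmatrix},
\]
so (\ref{three}) says that $\mathcal U_y-\mathcal W_\tau+[\mathcal U,\mathcal W]=0$. Let $V=(V_1,V_2,V_3)^{\mathsf T}$ solve $V_\tau=\mathcal UV$, with $V=(0,0,1)^{\mathsf T}$ for $\tau\ge\tau_1$. It is differentiable in $y$ because $a,b\in C^1_yL^2_\tau$. The vector $V_y-\mathcal WV$ solves the same equation in $\tau$ and vanishes for $\tau\ge\tau_1$. Hence $V_y=\mathcal WV$ everywhere.

For $\tau\le-y$ we have $(V_1,V_2)^{\mathsf T}=e^{i\lambda\tau}S(y)$, where
\[
S'=i\begin{pmatrix}0&p_0\\p_0&\lambda\end{pmatrix}S,\qquad S_1(0)=0,\quad|S_2(0)|=R_f(\lambda).
\]
The propagator of this equation over $[0,\rho]$ is unitary. Since $\int p_0=\pi/2$, for $\lambda=0$ it exchanges the two components, up to the factor $i$. For general $\lambda$ it differs from this matrix by at most $\rho|\lambda|$. Also, $S_1$ is constant for $y\ge\rho$. Since $a=0$ for $\tau\le-\rho$, we conclude that
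\[
|V_1(y,-\rho)|=|S_1(\rho)|\ge\tfrac12R_f(\lambda)\qquad\text{for } y\ge\rho,\ |\lambda|\le B .
\]

By (ii) there is a sequence $y\to\infty$ along which $b\to0$ in $L^2(-\rho,\tau_1)$. Along it, $V$ converges on this interval to the solution with potentials $(a_+,0)$. So $|V_1(y,-\rho)|\to R_{a_+}(\lambda)$. It follows that $G_{a_+}\ge G_f-\log4$ on $[-B,B]$. Applying (\ref{trace}) to $a_+$ and to $f$, we get
\[
\|a_+\|^2\ge m-B^{-2}H-\pi^{-1}B\log4\ge m-2H^{1/3}.\qedhere
\]
\end{proof}

We now restate this result for the interaction system.

\begin{lemma}[one step]\label{Lstep}
For $1\le j\le J$ there is a constant $C_j$ with the following property. Let $0\ne F\in H^1(\R)$ have compact support in $(-\infty,X_0)$. Then there is $P\in C_c^\infty((X_0,\infty))$, with $\|P\|^2\le C_jH(F)^{1/3}$, such that the solution with $A_j(0)=F$, $\Psi_{j-1}(0)=P$ and all other data zero satisfies the following, where $v=v_{j-1}$.
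\begin{enumerate}
\item[(i)] Only $A_{j-1}$, $A_j$ and $\Psi_{j-1}$ are nonzero.
\item[(ii)] The function $A_{j-1}(T,\cdot+vT)$ is supported in a compact interval $I$ independent of $T\ge0$. As $T\to\infty$ it converges in $L^2$ to $F_+\in H^1$, and
\[
H(F_+)\le C_jH(F),\qquad\|F\|^2-C_jH(F)^{1/3}\le\|F_+\|^2\le\|F\|^2 .
\]
\item[(iii)] There is a sequence $T_n\to\infty$ along which $A_j(T_n,\cdot+vT_n)$ and $\Psi_{j-1}(T_n,\cdot+vT_n)$ tend to zero in $L^2_{\rm loc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By translation assume $X_0=0$. Put $w=w_{j-1}$, $g=g_{j-1}$, $\alpha=v-w$, $\beta=v_j-w$ and $c=\beta/(\beta-\alpha)>1$. In the variables $y=X-wT$ and $\tau=c(vT-X)$,
\[
\partial_T+v\partial_X=\alpha\partial_y,\qquad\partial_T+v_j\partial_X=\beta(\partial_y-\partial_\tau),\qquad\partial_T+w\partial_X=c\alpha\partial_\tau .
\]
When the other components vanish, the substitution
\[
gA_{j-1}=\sqrt{c\alpha\beta}\,a,\qquad gA_j=\alpha\sqrt c\,b,\qquad g\Psi_{j-1}=\sqrt{\alpha\beta}\,p
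\]
turns the interaction system into (\ref{three}).

Define $f$ by $gF(X)=\alpha\sqrt c\,f((1-c)X)$ and apply Lemma \ref{Ldep}. At $T=0$ we have $y=X$ and $\tau+y=(1-c)X$. By part (i) of that lemma, the solution has the required data, with $gP=\sqrt{\alpha\beta}\,p_0$. It is continuous and has bounded support on bounded time intervals, so it is the solution of Lemma \ref{Lsolv}.

Part (iii) of Lemma \ref{Ldep} and dominated convergence give the limit $gF_+(X)=\sqrt{c\alpha\beta}\,a_+(-cX)$. Since $c-1=c\alpha/\beta$,
\[
\|F\|^2=\alpha\beta g^{-2}\|f\|^2,\qquad\|F_+\|^2=\alpha\beta g^{-2}\|a_+\|^2 .
\]
The rescalings change $H$ by at most a factor depending on $j$. This proves (ii) and the bound for $P$. By parts (i) and (ii) of Lemma \ref{Ldep}, $|A_j|^2+|\Psi_{j-1}|^2$ is integrable over every half-strip $T\ge0$, $|X-vT|\le R$. A diagonal choice of times gives (iii).
\end{proof}

\subsection{Descent along the ladder}

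\begin{theorem}[complete descent]\label{Tdescent}
For $0\le j\le J$ and $0<\eta<1$ there is $h_j(\eta)>0$ with the following property. Let $0\ne F\in H^1$ have compact support in $(-\infty,X_0)$, and let $h(F)\le h_j(\eta)$. Then there exist $P_0,\dots,P_{j-1}\in C_c^\infty((X_0,\infty))$ and $T_*\ge0$ such that
\[
\sum_l\|P_l\|^2\le\eta\|F\|^2,\qquad\|A_0(T_*)\|^2\ge(1-\eta)\|F\|^2 .
\]
Here the solution has data $A_j(0)=F$ and $\Psi_l(0)=P_l$ for $l<j$, and all other data are zero.
\end{theorem}

\begin{proof}
We use induction on $j$. For $j=0$ take $T_*=0$. For $j\ge1$ choose $h_j=h_j(\eta)$ so that
\[
C_jh_j^{1/3}\le\eta/2,\qquad8C_jh_j\le h_{j-1}(\eta/2).
\]
Lemma \ref{Lstep} gives $P_{j-1}=P$, together with $F_+$, $I$ and $T_n$, such that
\[
\|P_{j-1}\|^2\le\tfrac\eta2\|F\|^2,\qquad\|F_+\|^2\ge(1-\tfrac\eta2)\|F\|^2,\qquad h(F_+)\le h_{j-1}(\eta/2).
\]
Apply the induction hypothesis to $F_+$ with $\eta/2$. We obtain pulses $P_0^+,\dots,P_{j-2}^+$ supported to the right of $I$, a solution $(A^+,\Psi^+)$ and a time $T_+$. With $v=v_{j-1}$, put
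\[
P_l(X)=P_l^+\big(X-(v-w_l)T_n\big),\qquad l\le j-2 .
\]
For large $n$ these pulses are supported in $(X_0,\infty)$. Also, $\sum_{l<j}\|P_l\|^2\le\eta\|F\|^2$.

For $T\le T_n$ the free waves $P_l(X-w_lT)$, $l\le j-2$, lie to the right of $I+vT$, so they do not meet $A_{j-1}$. They are not coupled to $A_j$. Hence on $[0,T_n]$ the exact solution consists of these free waves and the solution of Lemma \ref{Lstep}.

Translate its value at $T_n$ by $vT_n$. The result is bounded in $L^2$ and converges in $L^2_{\rm loc}$ to the initial value of $(A^+,\Psi^+)$. Finite speed of propagation and continuous dependence give
\[
\liminf_{n\to\infty}\|A_0(T_n+T_+)\|^2\ge\|A_0^+(T_+)\|^2\ge(1-\tfrac\eta2)^2\|F\|^2>(1-\eta)\|F\|^2 .
\]
It remains to take $T_*=T_n+T_+$ with $n$ large.
\end{proof}

\begin{corollary}[complete ascent]\label{Cascent}
Let $d\in\{1,2\}$, $J\ge1$ and $0<\delta<1$. The interaction system has a smooth solution on some interval $[0,T_*]$, compactly supported in $\R^d$, such that $A_j(T_*)=0$ for $j<J$ and
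\[
\sum_{j\ge1}\|A_j(0)\|^2\le\delta,\qquad\|A_J(T_*)\|\ge1,\qquad\sum_j\|\Psi_j(T_*)\|^2\le\delta .
\]
\end{corollary}

\begin{proof}
The function $F(X)=L^{-1/2}\theta(X/L)/\|\theta\|$ has norm one, and $h(F)\to0$ as $L\to\infty$. Apply Theorem \ref{Tdescent} with $j=J$, $\eta=\delta/3$ and $L$ large. The data are smooth, and conservation of mass gives $\sum_{j\ge1}\|A_j(T_*)\|^2\le\eta$.

If $d=2$, multiply all the data by a smooth function $0\le\chi(Y)\le1$ which equals $1$ on $[0,1]$ and is supported in $[-\eta,1+\eta]$. Then $\sum_j\|\Psi_j(0)\|^2\le3\eta$. The lines with $Y\notin[0,1]$ contribute at most $2\eta$ to $\sum_j\|A_j\|^2$ at any time. So $\sum_{j\ge1}\|A_j(T_*)\|^2\le3\eta$.

In both dimensions we finish by applying the symmetry which replaces $(A,\Psi)$ with $(\bar A,\bar\Psi)(T_*-T,-X,Y)$.
\end{proof}

\section{Superposition principle and generic growth}

\begin{lemma}[superposition of distant solutions]\label{Lsup}
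Let $\sigma\ge2$, $U_0,V_0\in H^\sigma$ and $t_*\ge0$. Let $\mathcal Q$ be the energy $\mathcal E$, or a functional $\int(q_1|\hat u|^2+q_2|\hat N|^2)\,d\xi$ with measurable weights $0\le q_1,q_2\le C\la\xi\ra^{2\sigma}$. Then
\[
\lim_{|z|\to\infty}\mathcal Q\big(\mathcal S(t_*)(U_0+V_0(\cdot-z))\big)=\mathcal Q(\mathcal S(t_*)U_0)+\mathcal Q(\mathcal S(t_*)V_0).
\]
\end{lemma}

\begin{proof}
The space $H^\sigma$ is an algebra in which $C_c^\infty$ is dense. Hence $\|f_1f_2(\cdot-z)\|_{H^\sigma}\to0$ uniformly for $f_1,f_2$ in compact sets. It follows that $\mathcal S(t)U_0+(\mathcal S(t)V_0)(\cdot-z)$ solves (\ref{sys}) with a residual tending to zero in $C([0,t_*];H^\sigma)$. By Gronwall's inequality and a continuity argument, it differs from the exact solution by $o(1)$ in the same space. The quadratic cross terms in $\mathcal Q$ tend to zero by the Riemann--Lebesgue lemma, and the cubic ones by the product estimate above.
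\end{proof}

\begin{proof}[Proof of Theorem \ref{Ttransfer}]
Choose $J\ge1$ with $k_J>K$, and then $\delta>0$ with $(2+\la k_J\ra^{2\sigma})\delta<\eta$. Take the solution of Corollary \ref{Cascent}. Evaluating the conserved quantity (\ref{e}) at $T_*$, we get
\[
e\ge1,\qquad k_J^2\|A_J(T_*)\|^2\ge e-2\delta .
\]
Let $U^\varepsilon(t)=\mathcal S(t)U^{(1)}(0)$ and $t_*=T_*/\varepsilon$. The cubic part of $\mathcal E(U^\varepsilon(0))$ is $O(\varepsilon\mu^2)$. Recall that $k_0=1$, $\kappa_j<1$ and $4g_j^2=2/\omega_j$. By (\ref{weights}) and Theorem \ref{Tapprox}, as $\varepsilon\to0$,
\begin{gather*}
\mathcal E(U^\varepsilon(0))=\mu^2(e+o(1)),\qquad\|U^\varepsilon(0)\|^2\le\mu^2(2e+o(1)),\\
\int_{|\xi|\ge2}\la\xi\ra^{2\sigma}|\hat U^\varepsilon(0)|^2\,d\xi\le\mu^2\big(\la k_J\ra^{2\sigma}\delta+o(1)\big),\\
\int_{|\xi|\ge K}|\xi|^2|\hat u^\varepsilon(t_*)|^2\,d\xi\ge\mu^2(e-2\delta-o(1)).
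\end{gather*}

Let $M$ be the integer part of $E/(e\mu^2)$. Since $\mu\to0$, we have $M\mu^2\to E/e$. For small $\varepsilon$, the four quantities above, multiplied by $M$, therefore satisfy the strict inequalities (\ref{init}) and (\ref{final}). Fix such an $\varepsilon$. Let $U_0$ be a sum of $M$ translates of $U^\varepsilon(0)$, each placed sufficiently far from the preceding ones. Applying Lemma \ref{Lsup} $M-1$ times, at the times $0$ and $t_*$, proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tgeneric}]
We use the Baire scheme of \cite{H}, \cite{GG}. Choose $s_l\to1$ with $1<s_l\le\min(2,\sigma)$, and put
\[
\mathcal O_l=\{U_0\in H^\sigma:\ \|u(t)\|_{H^{s_l}}>l\text{ for some }t\ge0\}.
\]
These sets are open by continuity of the flow.

To prove density, let $U_0\in H^\infty$ and $2\le\sigma'<\infty$. Apply Theorem \ref{Ttransfer} with the index $\sigma'$ and $\eta=1/2$. Take $E$ as small as desired, and then take $K$ so large that $EK^{2s_l-2}>2l^2$. We obtain $V_0\in\mathcal O_l\cap C_c^\infty$ which is arbitrarily small in $H^{\sigma'}$. By Lemma \ref{Lsup}, $U_0+V_0(\cdot-z)\in\mathcal O_l$ for large $|z|$. Thus $\mathcal O_l$ is dense.

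By Baire's theorem, $\bigcap_l\mathcal O_l$ is a dense $G_\delta$ set. For data in this set, $\|u(t)\|_{H^s}$ is unbounded on $t\ge0$ whenever $1<s\le\sigma$. It is bounded on compact time intervals, so its upper limit is infinite.
\end{proof}

\section{Transfer in polynomial time}

The construction of Section 5 gives no useful bound on time. For large $s$ we can afford to waste most of the meson energy. We then take a very weak nucleon wave, on which the mesons act as a prescribed sequence of gratings. Each grating exchanges two adjacent modes, as a $\pi$-pulse does in optics.

In this section $J\ge2$, and $C$ denotes absolute constants which may change from line to line.

\begin{proposition}[fast transfer]\label{Pfast}
There is an absolute constant $C_0\ge1$ such that for every $J\ge2$ there exist $U_0\in C_c^\infty$ and $0<t_*\le J^{C_0}$ with
\[
\|U_0\|_{H^\sigma}\le C_\sigma J^{-1}\ \text{ for all }\sigma\ge0,\qquad\int_{|\xi|\ge\sqrt J/2}|\hat u(t_*)|^2\,d\xi\ge J^{-C_0}.
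\]
The constant $C_\sigma$ depends only on $\sigma$.
\end{proposition}

\begin{proof}
\emph{The envelopes.} We construct free waves $\Psi_j$ and an approximate solution of (\ref{IA}). Put $\Theta(y)=\frac\pi2\int_{-\infty}^y\theta$, $T_0=0$ and $L_0=L\ge1$. Suppose that at time $T_j$ the only nonzero nucleon envelope is $A_j$. Suppose also that it is a unimodular constant times a translate of $L_j^{-1/2}\theta(X/L_j)/\|\theta\|$. For $j=0$ this is our choice of data.

Put $\alpha=v_j-w_j$, $\beta=v_{j+1}-w_j$ and $y=X-w_jT-X_j$. Choose $X_j$ so that the interval of length $L_j$ carrying $A_j(T_j)$ is $-L_j<y<0$. Then $A_j(T_j)=\alpha^{-1/2}G(T_j-y/\alpha)$, where $G$ is supported in $(T_j,T_j+L_j/\alpha)$ and $\|G\|=1$. For all $T$ define
\[
\Psi_j=g_j^{-1}\sqrt{\alpha\beta}\,\Theta'(y).
\]
For $T_j\le T\le T_{j+1}:=T_j+L_j+1$ put
\[
A_j=\alpha^{-1/2}G(T-y/\alpha)\cos\Theta(y),\qquad A_{j+1}=i\beta^{-1/2}G(T-y/\beta)\sin\Theta(y),
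\]
and let the other $A_l$ vanish.

Near $T_j$ this is the free wave $A_j$. Since $\beta>\alpha>1$, near $T_{j+1}$ it is a free wave $A_{j+1}$ of the assumed form. That wave lies in $y>1$ and has length $L_{j+1}=L_j\beta/\alpha$. The construction therefore continues, and gives smooth functions on $[0,T_*]$ with $T_*=T_J$. Since $\beta/\alpha\le(k_{j+1}/k_j)^2$, we have $L\le L_j\le k_J^2L$.

On $[T_j,T_{j+1}]$ the pulse $\Psi_{j-1}$ is behind $A_j$, and $\Psi_{j+1}$ is ahead of $A_{j+1}$. Indeed, the first statement holds at $T_j$, the second holds at $T_{j+1}$, and the mesons are slower than the nucleons. So the residuals $\varrho_l$ in (\ref{IA}) vanish except for $l=j,j+1$. Direct substitution gives
\[
|\varrho_j|+|\varrho_{j+1}|\le2\sqrt\beta\,\Theta'(y)\,|G(T-y/\alpha)-G(T-y/\beta)| .
\]
Their $L^1_TL^2_X$ norms are at most $C\sqrt\beta\,\|G'\|_{L^1}\le C\beta L^{-1/2}$. We fix $L=J^C$ so that
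\begin{equation}
\int_0^{T_*}\sum_l\|\varrho_l\|\,dT\le\tfrac18 .  \label{smallres}
\end{equation}

If $d=2$, multiply every $A_l$ by a fixed $\chi_1(Y)\in C_c^\infty$ of norm one. Multiply every $\Psi_l$ by a fixed real $\chi_2(Y)\in C_c^\infty$ equal to $1$ on the support of $\chi_1$. This preserves (\ref{smallres}). The time $T_*$, the diameters of the supports, and all derivatives of the envelopes up to order six are now bounded by $J^C$.

\emph{The exact solution.} Define $U^{(1)}$ by (\ref{ansatz}), and put
\[
U_0=\big(\varepsilon^2u^{(1)}(0),\,N^{(1)}(0)\big),\qquad t_*=T_*/\varepsilon .
\]
The $\Psi_j(0)$ are translates of one profile, with amplitudes at most $J^C$, and the Sobolev norms of $A_0(0)$ are bounded independently of $L\ge1$. Hence $\|U_0\|_{H^\sigma}\le C_\sigma J^C\mu$, where the exponent does not depend on $\sigma$. We take $\varepsilon=J^{-C_1}$ with a large absolute constant $C_1$. The bound on $U_0$ follows, and so does $\sup_t\|u(t)\|_{H^1}\le C$. The constants $C$ below do not depend on $C_1$.

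Let $\tilde u$ be $u^{(1)}$ plus the correctors (\ref{corr}) of the first equation in (\ref{sys}). By Lemma \ref{Lres} and (\ref{bounds}), their denominators have modulus at least $J^{-C}$. Thus
\[
\|\tilde u-u^{(1)}\|\le J^C\varepsilon\mu,\qquad\|\tilde u\|\le J^C\mu,\qquad\|\tilde u\|_{L^\infty}\le J^C\varepsilon .
\]
By (\ref{taylor}),
\[
\big\|(\partial_t-i\Delta-i\re N^{(1)})\tilde u\big\|\le\varepsilon\mu\sum_l\|\varrho_l\|+J^C\varepsilon^{3/2}\mu .
\]
Let $N^0=e^{-it\la D\ra}N^{(1)}(0)$. Since the $\Psi_j$ are free waves, (\ref{taylor}) and Duhamel's formula in the norm $\|\hat f\|_{L^1}$ give $\|N^0-N^{(1)}\|_{L^\infty}\le J^C\varepsilon^{3/2}$ for $t\le t_*$. The exact solution has $\|u\|=\varepsilon^2\mu$, so
\[
\|N(t)-N^0(t)\|\le\int_0^t\|u\|_{L^4}^2\,dt'\le Ct\,\|u\|\sup_{t'}\|u(t')\|_{H^1}\le J^C\varepsilon\mu .
\]

The operator $\partial_t-i\Delta-i\re N$ has a real potential, so its evolution preserves the $L^2$ norm. We apply it to $\varepsilon^{-2}u-\tilde u$ and integrate the preceding estimates over $[0,t_*]$. Together with (\ref{smallres}) this yields
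\[
\|\varepsilon^{-2}u(t_*)-u^{(1)}(t_*)\|\le\mu\big(\tfrac18+J^C\varepsilon^{1/2}\big)\le\mu/4
\]
for large $C_1$. The function $u^{(1)}(t_*)$ is a single wavepacket of norm $\mu$ with wavenumber $k_J\ge\sqrt J$. Its Fourier transform has norm at most $J^C\varepsilon^{3/4}\mu\le\mu/4$ on $|\xi-k_Je_1|>1/2$. Hence $\hat u(t_*)$ has norm at least $\varepsilon^2\mu/2$ on $|\xi|\ge\sqrt J/2$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tpoly}]
Put $s_0=C_0+2$ and $\gamma_0=1/(2C_0)$. As $J\to\infty$, the data of Proposition \ref{Pfast} tend to zero in $H^\infty$, and their solutions satisfy
\[
(1+t_*)^{-\gamma_0}\|u(t_*)\|_{H^{s_0}}\ge cJ^{1/2}
\]
with an absolute $c>0$. By Lemma \ref{Lsup}, as in the proof of Theorem \ref{Tgeneric}, the open sets
\[
\{U_0\in H^\infty:\ \|u(t)\|_{H^{s_0}}>l(1+t)^{\gamma_0}\text{ for some }t\ge0\},\qquad l=1,2,\dots,
\]
are dense. On their intersection, $\limsup_{t\to+\infty}t^{-\gamma_0}\|u(t)\|_{H^{s_0}}=\infty$. For $s\ge s_0$, interpolation with the uniform $H^1$ bound gives
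\[
\|u(t)\|_{H^s}\ge c(s,U_0)\,\|u(t)\|_{H^{s_0}}^{(s-1)/(s_0-1)} .
\]
The theorem follows with $\gamma=\gamma_0/(s_0-1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} A. Babin and A. Figotin, \emph{Nonlinear dynamics of a system of particle-like wavepackets}, arXiv preprint (2006).

\bibitem{BC} V. Borges and T. Chan, \emph{Scattering for the Klein--Gordon--Schr\"odinger system in three dimensions with radial data}, arXiv:2604.10366.

\bibitem{B} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000), 32--56.

\bibitem{C1} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{C2} X. Chen, \emph{A note on the sharp growth of Sobolev norms for the defocusing cubic NLS on the square torus}, arXiv:2612.24938.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

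\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.

\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GP} A. Gr\"unrock and H. Pecher, \emph{Bounds in time for the Klein--Gordon--Schr\"odinger and the Zakharov system}, arXiv:math/0401352.

\bibitem{HKT} M. Hamano, H. Kikuchi and K. Tomioka, \emph{Constrained minimization problem and unbounded dynamics for the four-dimensional Klein--Gordon--Schr\"odinger system}, arXiv:2611.06094.

\bibitem{H} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014), 929--964.

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi 3 (2015), e4.

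\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Resonant one dimensional nonlinear geometric optics}, J. Funct. Anal. 114 (1993), 106--231.

\bibitem{KRB} D. J. Kaup, A. Reiman and A. Bers, \emph{Space-time evolution of nonlinear three-wave interactions. I. Interaction in a homogeneous medium}, Rev. Mod. Phys. 51 (1979), 275--309.

\bibitem{OT} T. Ozawa and Y. Tsutsumi, \emph{Asymptotic behavior of solutions for the coupled Klein--Gordon--Schr\"odinger equations}, in: Spectral and Scattering Theory and Applications, Math. Soc. Japan, 1994.

\bibitem{P} O. Pocovnicu, \emph{Explicit formula for the solution of the Szeg\H{o} equation on the real line and applications}, arXiv:1012.2943.

\bibitem{Sh} A. Shimomura, \emph{Scattering theory for the coupled Klein--Gordon--Schr\"odinger equations in two space dimensions}, J. Math. Sci. Univ. Tokyo 10 (2003), 661--685.

\bibitem{You} C. You, \emph{Large time behavior of the Klein--Gordon--Schr\"odinger system}, arXiv:2506.09863.

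\bibitem{ZM} V. E. Zakharov and S. V. Manakov, \emph{Resonant interaction of wave packets in nonlinear media}, JETP Lett. 18 (1973), 243--245.

\end{thebibliography}

\end{document}
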